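\documentclass[oneside,final,11pt]{amsart}

\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cc}{\mathfrak c}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}\newtheorem{teo}{Theorem}[section]
\theoremstyle{plain}\newtheorem{prop}[teo]{Proposition}
\theoremstyle{plain}\newtheorem{lem}[teo]{Lemma}
\theoremstyle{plain}\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}\newtheorem{defin}[teo]{Definition}
\theoremstyle{remark}\newtheorem{rem}[teo]{Remark}

\title[On the Lindel\"of property of powers of $C_p(X)$]{On the Lindel\"of property of powers of $C_p(X)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Arhangel'skii asked whether the square of a Lindel\"of function space $C_p(X)$ must be Lindel\"of. We give a negative answer in $ZFC$: there is a separable, $\sigma$-compact, one-dimensional space $X$ such that $C_p(X)$ is Lindel\"of and $C_p(X)\times C_p(X)$ is not even normal. More generally, the first power of $C_p(X)$ that fails to be Lindel\"of can be any prescribed one among $2,3,\ldots,\omega$. We also obtain a weakly Lindel\"of normed space whose square is not weakly Lindel\"of.
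\end{abstract}

\maketitle

\section{Introduction}

The Sorgenfrey line shows that the square of a Lindel\"of space need not be Lindel\"of. Whether this can happen to a function space is one of the oldest questions of $C_p$-theory. Given a Tychonoff space $X$, we write $C_p(X)$ for the set $C(X)$ of continuous real functions on $X$ with the topology of pointwise convergence. The problem, due to Arhangel'skii (see \cite{ArhProblems, ArhBook}), is the following: {\it if $C_p(X)$ is Lindel\"of, must $C_p(X)\times C_p(X)$ be Lindel\"of?} It is the topological counterpart of a question of Corson \cite{Corson} about the weak topology of Banach spaces.

We first review the closest earlier results. Pol proved that if $K$ is a zero-dimensional compact space and $C_p(K)$ is Lindel\"of, then $C_p(K)^\omega$ is Lindel\"of (see \cite[\S IV.8]{ArhBook}). Okunev \cite{Okunev} showed that the problem has a positive answer whenever $\dim X=0$, where $\dim$ is the covering dimension. In the negative direction, there are pairs of different spaces $X$ and $Y$ such that $C_p(X)$ and $C_p(Y)$ are Lindel\"of but $C_p(X)\times C_p(Y)$ is not. Such a pair was obtained through forcing by Leiderman and Malykhin \cite{LM}. Okunev and Tamano \cite{OT} found one in $ZFC$, with $X$ and $Y$ separable and $\sigma$-compact. These examples do not settle the problem, because the function space of the topological sum of $X$ and $Y$ is already not Lindel\"of. To our knowledge, no counterexample for squares was available in $ZFC$.

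Our main result is Theorem \ref{main}. For every $d\in\{2,3,\ldots\}\cup\{\omega\}$ it provides, in $ZFC$, a separable $\sigma$-compact space $X$ such that $C_p(X)^n$ is Lindel\"of for all $n<d$, while $C_p(X)^d$ has a closed discrete subset of cardinality $\cc=2^{\aleph_0}$. The case $d=2$ solves Arhangel'skii's problem. In that case $\dim X=1$, which is optimal by Okunev's theorem. The case $d=\omega$ shows that the Lindel\"of property of all finite powers of $C_p(X)$ does not pass to the countable power.

The construction bears some resemblance to Correa's work on the $c_0$-extension property \cite{Correa}. A compact space is called {\it monolithic} if its separable closed subsets are metrizable. Correa extended Sobczyk's theorem to all Banach spaces with weak-star monolithic dual ball. Her method is to attach a sequence of functionals to the given operator, observe that the seminorm they define is separable, and solve the problem in the resulting separable space. She also isolated a basic obstruction, namely the separable nonmetrizable scattered compacta of height $3$. We work in a space where analogues of both phenomena occur. The space $X$ is a countable union of monolithic compacta. To each continuous map $X\to\R^n$ we attach a sequence of evaluations that controls it on all these compacta (Lemma \ref{onto}). For $n<d$, this reduces the Lindel\"of property to a question about sequences in separable metric spaces. At the same time, $X$ is built over the Cantor tree, which gives the standard compactum of height $3$, and the obstruction survives for maps into $\R^d$ (Proposition \ref{discrete}).

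It remains to make the same space treat $\R^n$ and $\R^d$ differently. We place a sphere at each node of the tree and, along certain branches, we require all functions to agree asymptotically at one chosen pair of antipodal points. The Borsuk--Ulam theorem supplies such a pair for a map into $\R^n$, whereas the inclusion of the sphere in $\R^d$ has none. The spheres are glued so that this requirement just says that a certain sequence converges to a certain point. For this reason the admissible functions form a full space $C(X)$ (Lemma \ref{space}).

Section \ref{sec:general} constructs a Lindel\"of space of parameters. Its proof is a diagonalization in the style of Bernstein, related to the work of Przymusi\'nski \cite{Przymusinski} and of Okunev and Tamano \cite{OT} on powers of spaces similar to the Michael line. The idea of passing from such spaces to function spaces on $\sigma$-compact spaces also comes from \cite{OT}, and the parametrization of functions by moduli of continuity goes back to Talagrand \cite{Talagrand}. Section \ref{sec:Cp} contains the examples and their consequences. Our spaces are not compact, and the normed spaces of Corollary \ref{normed} are not complete, so we make no claim about compact $X$ or about Corson's question for Banach spaces.

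\section{General Results}\label{sec:general}

We write $\N=\{1,2,\ldots\}$ and $D=\{0,1\}^{\N}$, and we let $T$ be the set of finite binary sequences. For $t\in T\cup D$, the set of elements of $D$ extending $t$ is denoted by $[t]$. Thus $[t]$ is clopen if $t\in T$, and $[t]=\{t\}$ if $t\in D$. The initial segment of $t$ of length $k$ is $t|k$. Given $A\subset D$, we denote by $D_A$ the set $D$ with the topology in which the points of $A$ are isolated and the other points keep their usual neighborhoods.

In this section $W$ is a fixed nonempty Polish space. We also fix a countable base $\mathcal V$ of $W^\N\times\N^\N$.

\begin{defin}
Given $A\subset D$ and a function $\varphi:D\setminus A\to W$, we denote by $P(A,\varphi)$ the subspace of $(D_A)^\N\times W^\N\times\N^\N$ formed by the triples $(s,w,m)$ such that the points $s_1,s_2,\ldots$ are pairwise distinct and $w_i=\varphi(s_i)$ whenever $s_i\notin A$.
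\end{defin}

Our aim is Proposition \ref{param}, which says that $P(A,\varphi)$ is Lindel\"of for a suitable choice of $A$ and $\varphi$. The proof uses an auxiliary metrizable space that does not depend on this choice. Let $Q=D\times\{0,1\}$, where $D\times\{0\}$ is a clopen copy of $D$ and every point of $D\times\{1\}$ is isolated. Let $R$ be the subspace of $Q^\N\times W^\N\times\N^\N$ formed by the points
\[r=\big((s_i,\epsilon_i)_{i\in\N},w,m\big)\]
such that the $s_i$ are pairwise distinct. It is a $G_\delta$ subset of a completely metrizable space, so it is completely metrizable. We call an index $i$ {\it free} for $r$ if $\epsilon_i=0$, and we set
\[F(r)=\{s_i:\epsilon_i=0\}.\]
A continuous map $\rho:D\to R$ is called {\it separated} if $F(\rho(a))\cap F(\rho(b))=\emptyset$ for all distinct $a,b\in D$. These sets are allowed to be empty.

A {\it box} of length $k$ is a list $O=(\epsilon_1,\ldots,\epsilon_k;U_1,\ldots,U_k;V)$, where $\epsilon_i\in\{0,1\}$, $V\in\mathcal V$ and:
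\begin{itemize}
\item if $\epsilon_i=0$, then $U_i=[t]$ for some $t\in T$, and we say that $i$ is {\it free} for $O$;
\item if $\epsilon_i=1$, then $U_i$ is a singleton in $D$, whose element is called a {\it parameter} of $O$.
\end{itemize}
We let $R(O)$ be the set of points of $R$ that have the given $\epsilon_1,\ldots,\epsilon_k$ and satisfy
\begin{equation}\label{box}
s_i\in U_i\ \text{ for all } i\le k,\qquad (w,m)\in V.
\end{equation}
The sets $R(O)$ form a base of $R$. Only countably many boxes have all their parameters in a given countable set.

\begin{lem}\label{dichotomy}
Let $Z$ be a closed subset of $R$ that does not contain the range of any separated map. Then one can assign a point $c(O)\in D$ to each box $O$ in such a way that, for every $r\in Z$, there is a box $O$ with $r\in R(O)$ and $c(O)\in F(r)$.
\end{lem}
\begin{proof}
We claim that for every nonempty closed $Z'\subset Z$ there are a box $O$ and an index $i$, free for $O$, such that $R(O)\cap Z'$ is nonempty and the coordinate $s_i$ is constant on it.

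Suppose that this fails for $Z'$, and fix a complete metric on $R$. By recursion on $k\ge1$ we choose boxes $O_t$, $t\in\{0,1\}^k$, such that:
\begin{enumerate}
\item[(a)] $O_t$ has length at least $k$, and $R(O_t)$ meets $Z'$ and has diameter at most $1/k$;
\item[(b)] if $k>1$, then the closure of $R(O_t)$ is contained in $R(O_{t|(k-1)})$;
\item[(c)] if $t,t'\in\{0,1\}^k$ are distinct, $i\le k$ is free for $O_t$ and $j\le k$ is free for $O_{t'}$, then the set $U_i$ of $O_t$ is disjoint from the set $U_j$ of $O_{t'}$.
\end{enumerate}
At step $k$ we first choose boxes satisfying (a) and (b). Consider one instance $t,t',i,j$ of (c) and pick $r'\in R(O_{t'})\cap Z'$. Since $s_i$ is not constant on $R(O_t)\cap Z'$, this set contains a point $r$ with $s_i(r)\ne s_j(r')$. We shrink $U_i$ and $U_j$ to disjoint basic clopen neighborhoods of these two points. This preserves (a), (b) and the instances of (c) already treated, so step $k$ is completed after finitely many repetitions.

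For $a\in D$, let $\rho(a)$ be the unique point of $\bigcap_k R(O_{a|k})$. By (a) and (b), $\rho$ is a well-defined continuous map into $Z'$. By (c), it is separated. This contradiction proves the claim.

Now put $Z_0=Z$. As long as $Z_\xi\ne\emptyset$, apply the claim to $Z_\xi$, obtaining a box $O_\xi$ and a constant value $c_\xi$, and put $Z_{\xi+1}=Z_\xi\setminus R(O_\xi)$. At limit ordinals take intersections. These closed sets decrease strictly, so they eventually become empty. The boxes $O_\xi$ are distinct, because $R(O_\xi)$ meets $Z_\xi$ and misses $Z_{\xi+1}$. Set $c(O_\xi)=c_\xi$ and define $c$ arbitrarily on the other boxes. Every $r\in Z$ belongs to $R(O_\xi)\cap Z_\xi$ for some $\xi$, and then $c_\xi\in F(r)$.
\end{proof}

\begin{lem}\label{diagonal}
There are a dense set $A\subset D$ of cardinality $\cc$ and a function $\varphi:D\setminus A\to W$ such that the range of every separated map contains a point $r$ satisfying
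\begin{equation}\label{good}
s_i\notin A\ \text{ and }\ w_i=\varphi(s_i),\quad\text{for every index $i$ that is free for $r$.}
\end{equation}
\end{lem}
\begin{proof}
Since $\vert R\vert=\cc$ and $D$ is separable, there are at most $\cc$ separated maps. List them as $(\rho_\xi)_{\xi<\cc}$ and list $T$ as $(t_\xi)_{\xi<\cc}$, allowing repetitions. We choose points $r_\xi\in\rho_\xi[D]$ and $\alpha_\xi\in D$ by recursion. At step $\xi$, the set
\[G_\xi=\bigcup_{\eta<\xi}\big(F(r_\eta)\cup\{\alpha_\eta\}\big)\]
has cardinality at most $\vert\xi\vert+\aleph_0<\cc$. The sets $F(\rho_\xi(a))$, $a\in D$, are pairwise disjoint, so we can choose $r_\xi\in\rho_\xi[D]$ with $F(r_\xi)\cap G_\xi=\emptyset$. We then choose $\alpha_\xi\in[t_\xi]\setminus(G_\xi\cup F(r_\xi))$.

The set $A=\{\alpha_\xi:\xi<\cc\}$ is dense, has cardinality $\cc$ and misses every $F(r_\xi)$. The sets $F(r_\xi)$ are pairwise disjoint, and the coordinates $s_i$ of each $r_\xi$ are distinct. Hence we can define $\varphi$ on $F(r_\xi)$ so that $r_\xi$ satisfies \eqref{good}. On the remaining points of $D\setminus A$ we define $\varphi$ arbitrarily.
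\end{proof}

\begin{prop}\label{param}
If $A$ and $\varphi$ are as in Lemma \ref{diagonal}, then $P=P(A,\varphi)$ is Lindel\"of.
\end{prop}
\begin{proof}
Let $\mathcal U$ be an open cover of $P$. For a box $O$, let $P(O)$ be the set of points of $P$ satisfying \eqref{box}. We call $O$ {\it small} if $P(O)$ is contained in a member of $\mathcal U$. Let $Z$ be the set of all $r\in R$ such that:
\begin{enumerate}
\item[(a)] $r\notin R(O)$ for every small box $O$;
\item[(b)] $w_i=\varphi(s_i)$ whenever $\epsilon_i=1$ and $s_i\notin A$.
\end{enumerate}
The coordinate $s_i$ is locally constant on the clopen set where $\epsilon_i=1$, so (b) is a closed condition. Thus $Z$ is closed in $R$.

No point of $Z$ satisfies \eqref{good}. Indeed, if $r\in Z$ did, then by (b) its triple $(s,w,m)$ would belong to $P$, and hence to some $U\in\mathcal U$. For each free index $i$ we would have $s_i\notin A$, so the sets $[s_i|k]$ would form a neighborhood base of $s_i$ in $D_A$. Using these sets at the free indices and singletons at the others, we would get a box $O$ with $r\in R(O)$ and $P(O)\subset U$. This contradicts (a).

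By Lemma \ref{diagonal}, the set $Z$ therefore satisfies the hypothesis of Lemma \ref{dichotomy}. Let $c$ be the assignment given there. Closing off in countably many steps, we find a countable set $E\subset D$ such that $c(O)\in E$ whenever all the parameters of $O$ lie in $E$.

Fix $p=(s,w,m)\in P$. Let $r\in R$ be obtained from $p$ by setting $\epsilon_i=1$ if and only if $s_i\in E$. Then $F(r)\cap E=\emptyset$, and every box $O$ with $r\in R(O)$ has its parameters in $E$. Hence $c(O)\notin F(r)$ for all such boxes, which shows that $r\notin Z$. Since $p\in P$, the point $r$ satisfies (b), so it fails (a). Consequently $p\in P(O)$ for some small box $O$ with parameters in $E$. There are only countably many such boxes, and so $\mathcal U$ has a countable subcover.
\end{proof}

\section{The Lindel\"of property for $C_p(X)$ spaces}\label{sec:Cp}

Fix $d\in\{2,3,\ldots\}\cup\{\omega\}$. Let $H$ be the space of finitely supported real sequences $u=(u_1,u_2,\ldots)$ with $u_i=0$ for $i>d$, endowed with the Euclidean norm $\vert\cdot\vert$. Thus $H=\R^d$ when $d$ is finite. Let $S$ be the unit sphere of $H$ and, for $k\in\N$, set
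\begin{align*}
S_k&=\{u\in S: u_i=0\text{ for all }i>k\},\\
B_k&=\{u\in S_k:\text{the first nonzero coordinate of $u$ is at least }1/k\}.
\end{align*}
The sets $B_k$ are nonempty, compact and increasing. If $B=\bigcup_kB_k$, then $S$ is the disjoint union of $B$ and $-B$. The function
\[\lambda_k(u)=\frac{\dist(u,-B_k)-\dist(u,B_k)}{\dist(u,-B_k)+\dist(u,B_k)},\quad u\in S,\]
is continuous and odd, takes values in $[-1,1]$ and equals $1$ on $B_k$.

For $t\in T\cup D$ and $u\in S$, we define $e(t,u)\in H^D$ by
\[e(t,u)(s)=\begin{cases}
u,&\text{if }s\in[t],\\
\lambda_k(u)u,&\text{if $s\notin[t]$ and $k$ is the first place where $s$ and $t$ differ.}
\end{cases}\]
We give $H^D$ the product topology. The following properties are immediate from the definition:
\begin{enumerate}
\item[(E1)] The map $u\mapsto e(t,u)$ is continuous and injective. If $t\in T$, it is also continuous for the topology of uniform convergence on $D$.
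\item[(E2)] $e(t,-u)=e(t,u)-2u\chi_{[t]}$, because $\lambda_k(u)u$ is an even function of $u$.
\item[(E3)] If $u\in B_k$ and $t$ has length at least $k$, then $e(t,u)=e(t|k,u)$, because $\lambda_l(u)=1$ for all $l\ge k$.
\item[(E4)] $\lim_j e(s|j,u)=e(s,u)$, for all $s\in D$ and $u\in S$.
\end{enumerate}

Let $W$ be the topological sum of the spheres $S_k$. It is a Polish space, and we regard its elements as vectors through the obvious continuous surjection $W\to S$. Fix $A$ and $\varphi:D\setminus A\to W$ as in Lemma \ref{diagonal}, and write $P=P(A,\varphi)$. Consider the following subspaces of $H^D$:
\begin{align*}
\Omega&=\{e(t,u):t\in T\cup A,\ u\in S\},\\
\Omega_k&=\{e(t,u):\text{$t$ has length at most }k,\ u\in S_k\}\cup\{e(\alpha,-u):\alpha\in A,\ u\in B_k\}.
\end{align*}

\begin{lem}\label{pieces}
The sets $\Omega_k$ are compact and increasing, and their union is $\Omega$. Each $\Omega_k$ is a finite union of copies of $S_k$ and of products of $B_k$ with the one-point compactification of a discrete space. Moreover, every $x\in\Omega$ is a locally constant function on $D_A$.
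\end{lem}
\begin{proof}
The sets clearly increase, and they cover $\Omega$ by (E3). Given $t\in T$ of length $k$, let $L_t$ be the one-point compactification of the set $A\cap[t]$ with the discrete topology. The map $L_t\times B_k\to H^D$ given by
\[(\alpha,u)\mapsto e(t,u)-2u\chi_{\{\alpha\}},\qquad(\infty,u)\mapsto e(t,u)\]
is continuous and injective. By (E2) and (E3), it sends $(\alpha,u)$ to $e(\alpha,-u)$. Thus $\Omega_k$ is the union of the ranges of these $2^k$ maps and of finitely many copies of $S_k$. This description also shows that every $x\in\Omega$ agrees with a locally constant function on $D$, except possibly at one point of $A$. The last assertion follows.
\end{proof}

\begin{defin}
Let $s\in D$ and $u\in S$. A map $h:\Omega\to\R^n$ is {\it balanced at $(s,u)$} if
\[\lim_{j\to\infty}\big(h(e(s|j,u))-h(e(s|j,-u))\big)=0.\]
Let $\mathcal F$ be the set of continuous functions $h:\Omega\to\R$ that are balanced at $(s,\varphi(s))$ for every $s\in D\setminus A$. We denote by $X$ the set $\Omega$ with the weakest topology that makes all members of $\mathcal F$ continuous.
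\end{defin}

From now on, $\Omega$ always carries the product topology and $X$ carries the weaker one. For $\alpha\in A$, we denote by $z_\alpha:\Omega\to\R^d$ the evaluation $z_\alpha(x)=x(\alpha)$.

\begin{lem}\label{space}
The space $X$ is Tychonoff, separable and $\sigma$-compact. We have $C(X)=\mathcal F$, and $z_\alpha\in C(X)^d$ for every $\alpha\in A$. If $d$ is finite, then $\dim X=d-1$.
\end{lem}
\begin{proof}
If $\alpha\in A$ and $s\notin A$, then $\alpha\notin[s|j]$ for large $j$. By (E2), the coordinates of $z_\alpha$ therefore belong to $\mathcal F$. The elements of $\Omega$ are continuous on $D_A$, and $A$ is dense in $D_A$, so the maps $z_\alpha$ separate the points of $\Omega$. Hence $X$ is Tychonoff. The space $\Omega$ is $\sigma$-compact by Lemma \ref{pieces} and separable by (E1) and (E4). Its continuous image $X$ has the same two properties.

Clearly $\mathcal F\subset C(X)$. Given $s\in D\setminus A$, let $u$ be the one of the vectors $\pm\varphi(s)$ that belongs to $B$. By (E3), the sequence $e(s|j,u)$ is eventually equal to a fixed point $x_s\in\Omega$. So a function $h$ is balanced at $(s,\varphi(s))$ if and only if
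\[\lim_j h(e(s|j,-u))=h(x_s).\]
This holds for all $h\in\mathcal F$, which means that $e(s|j,-u)\to x_s$ in $X$. Consequently every $h\in C(X)$ is balanced at $(s,\varphi(s))$. Such an $h$ is also continuous on $\Omega$, and thus $C(X)=\mathcal F$.

Suppose that $d$ is finite. The topologies of $\Omega$ and $X$ agree on each compact set $\Omega_k$. By Lemma \ref{pieces}, the normal space $X$ is then a countable union of compact subspaces of dimension at most $d-1$, one of which is a $(d-1)$-sphere. The countable sum theorem \cite[Theorem~7.2.1]{Engelking} gives $\dim X=d-1$.
\end{proof}

\begin{rem}
If $u=(1,0,0,\ldots)$, then $e(t,-u)=u-2u\chi_{[t]}$. The set $\{\chi_{[t]}:t\in T\cup D\}\cup\{0\}$ is the Cantor tree compactum, a separable nonmetrizable scattered space of height $3$ of the kind considered in \cite{Correa}. So $\Omega$ contains a copy of this compactum with the branches outside $A$ removed. In the next proof, the function $\varphi$ compensates for the removed branches.
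\end{rem}

\begin{prop}\label{discrete}
The set $\{z_\alpha:\alpha\in A\}$ is a closed discrete subset of $C_p(X)^d$ of cardinality $\cc$.
\end{prop}
\begin{proof}
By (E2), for $\alpha,\beta\in A$ and $u\in S$ we have
\begin{equation}\label{detect}
z_\alpha(e(\beta,u))\ne z_\alpha(e(\beta,-u))\iff\alpha=\beta.
\end{equation}
Hence the maps $z_\alpha$ are distinct. Suppose that they have an accumulation point $f\in C_p(X)^d$. Then $z_\alpha\to f$ along some nonprincipal ultrafilter on $A$. This ultrafilter converges in $D$ to a point $s$. For $t\in T$, the function $e(t,u)$ is continuous on $D$, so $f(e(t,u))=e(t,u)(s)$. In particular,
\begin{equation}\label{identity}
f(e(s|j,u))=u,\quad\text{for all $j\in\N$ and $u\in S$.}
\end{equation}
If $s\notin A$, then \eqref{identity} shows that some coordinate of $f$ is not balanced at $(s,\varphi(s))$, contradicting Lemma \ref{space}. If $s\in A$, then \eqref{identity}, (E4) and the continuity of $f$ give $f(e(s,u))=u$ for all $u\in S$. But the ultrafilter is nonprincipal, so \eqref{detect} gives $f(e(s,u))=f(e(s,-u))$. This is again a contradiction.
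\end{proof}

We turn to the lower powers. Fix an integer $n$ with $1\le n<d$, and let $\Vert\cdot\Vert$ be the maximum norm of $\R^n$. The inequality $n<d$ is used only in the next lemma.

\begin{lem}\label{BU}
If $h:\Omega\to\R^n$ is continuous and $\alpha\in A$, then $h$ is balanced at $(\alpha,u)$ for some $u\in S$.
\end{lem}
\begin{proof}
The set $S_{n+1}$ is an $n$-dimensional sphere, and $u\mapsto h(e(\alpha,u))$ maps it continuously into $\R^n$. By the Borsuk--Ulam theorem, there is $u\in S_{n+1}$ with $h(e(\alpha,u))=h(e(\alpha,-u))$. Now apply (E4).
\end{proof}

We now describe the elements of $C(X)^n$ by means of sequences of evaluations. Let $\Gamma$ be the set of pairs $(p,h)$, where $p=(s,w,m)\in P$ and $h:\Omega\to\R^n$ is a map satisfying the following conditions for every $k\in\N$:
\begin{enumerate}
\item[(i)] $\Vert h(x)\Vert\le m(k)$, for all $x\in\Omega_k$.
\item[(ii)] $\Vert h(x)-h(y)\Vert\le1/k$, whenever $x\in\Omega_k$, $y\in\Omega$ and
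\[\max_{i\le m(k)}\vert x(s_i)-y(s_i)\vert<1/m(k).\]
\item[(iii)] $\Vert h(e(s_i|j,w_i))-h(e(s_i|j,-w_i))\Vert\le1/k$, whenever $i\le k$ and $j\ge m(k)$.
\end{enumerate}
Each of these conditions becomes weaker when $m(k)$ is increased.

\begin{lem}\label{onto}
A map $h:\Omega\to\R^n$ belongs to $C(X)^n$ if and only if $(p,h)\in\Gamma$ for some $p\in P$.
\end{lem}
\begin{proof}
Let $(p,h)\in\Gamma$, with $p=(s,w,m)$. Each point of $\Omega$ lies in $\Omega_k$ for all large $k$, so (ii) implies that $h$ is continuous on $\Omega$. Fix $a\in D\setminus A$. We must show that $h$ is balanced at $(a,\varphi(a))$. If $a=s_i$ for some $i$, then $w_i=\varphi(a)$ and this follows from (iii). Otherwise, let $u$ be the one of the vectors $\pm\varphi(a)$ that belongs to $B$, and take any $k$ with $u\in B_k$. For all large $j$, we have $e(a|j,u)=e(a|k,u)\in\Omega_k$, and $[a|j]$ contains none of the points $s_1,\ldots,s_{m(k)}$. For these $j$, (E2) and (ii) give
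\[\Vert h(e(a|j,u))-h(e(a|j,-u))\Vert\le1/k.\]
Since $k$ can be arbitrarily large, $h$ is balanced at $(a,\varphi(a))$. Therefore $h\in\mathcal F^n=C(X)^n$.

Conversely, let $h\in C(X)^n$ and fix $k$. For each $x\in\Omega_k$, choose a nonempty finite set $E_x\subset D$ and $\delta_x>0$ such that $\Vert h(x)-h(y)\Vert\le1/(2k)$ whenever $y\in\Omega$ and $\vert x-y\vert<2\delta_x$ on $E_x$. Finitely many of the sets $\{y:\vert x-y\vert<\delta_x\text{ on }E_x\}$ cover the compact space $\Omega_k$. Let $E_k$ be the union of the corresponding sets $E_x$, and let $\delta_k$ be the least of the corresponding numbers $\delta_x$. By the triangle inequality,
\[\Vert h(x)-h(y)\Vert\le1/k,\quad\text{if $x\in\Omega_k$, $y\in\Omega$ and $\vert x-y\vert<\delta_k$ on $E_k$.}\]
Let $(s_i)_{i\in\N}$ be an injective sequence in $D$ whose range contains every $E_k$. If $s_i\notin A$, put $w_i=\varphi(s_i)$. If $s_i\in A$, let $w_i\in W$ represent a vector given by Lemma \ref{BU} for $\alpha=s_i$. In both cases $h$ is balanced at $(s_i,w_i)$; in the first case this is Lemma \ref{space}. For each $k$, conditions (i), (ii) and (iii) now hold as soon as $m(k)$ is large enough. This defines $p=(s,w,m)\in P$ with $(p,h)\in\Gamma$.
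\end{proof}

\begin{lem}\label{closed}
The set $\Gamma$ is closed in $P\times\big([-\infty,+\infty]^n\big)^\Omega$.
\end{lem}
\begin{proof}
Let $(p^\nu,h^\nu)$ be a net in $\Gamma$ converging to $(p,h)$, and write $p^\nu=(s^\nu,w^\nu,m^\nu)$ and $p=(s,w,m)$. For each $k$, we eventually have $m^\nu(k)=m(k)$. Hence $(p,h)$ satisfies (i), and in particular $h$ takes values in $\R^n$.

Let $k$, $x$ and $y$ satisfy the hypothesis of (ii) for $p$. Since $x$ and $y$ are locally constant on $D_A$, they eventually satisfy that hypothesis for $p^\nu$. Thus $\Vert h^\nu(x)-h^\nu(y)\Vert\le1/k$ eventually, and (ii) passes to the limit.

To check (iii), we first observe that if $x^\nu,x\in\Omega$ and $x^\nu\to x$ uniformly on $D$, then $h^\nu(x^\nu)\to h(x)$. Indeed, take any $l$ with $x\in\Omega_l$. Eventually $m^\nu(l)=m(l)$ and $\sup_D\vert x-x^\nu\vert<1/m(l)$, so (ii) gives $\Vert h^\nu(x)-h^\nu(x^\nu)\Vert\le1/l$. The observation follows, because $l$ can be arbitrarily large and $h^\nu(x)\to h(x)$.

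Now fix $i\le k$ and $j\ge m(k)$. Eventually $m^\nu(k)=m(k)$ and $s^\nu_i|j=s_i|j$. Since $w_i^\nu\to w_i$, property (E1) shows that, for either choice of sign, $e(s_i^\nu|j,\pm w_i^\nu)$ converges to $e(s_i|j,\pm w_i)$ uniformly on $D$. By the observation, (iii) passes to the limit.
\end{proof}

\begin{teo}\label{main}
For every $d\in\{2,3,\ldots\}\cup\{\omega\}$ there is a separable $\sigma$-compact Tychonoff space $X$ such that:
\begin{enumerate}
\item[(a)] $C_p(X)^n$ is Lindel\"of, for every positive integer $n<d$.
\item[(b)] $C_p(X)^d$ has a closed discrete subset of cardinality $\cc$, and so it is not Lindel\"of.
\item[(c)] If $d$ is finite, then $\dim X=d-1$.
\end{enumerate}
\end{teo}
\begin{proof}
In view of Lemma \ref{space} and Proposition \ref{discrete}, only (a) remains to be proved. By Proposition \ref{param} and Lemma \ref{closed}, $\Gamma$ is a closed subspace of the product of a Lindel\"of space and a compact space. Hence $\Gamma$ is Lindel\"of. By Lemma \ref{onto}, the projection $(p,h)\mapsto h$ maps $\Gamma$ continuously onto $C_p(X)^n$.
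\end{proof}

The case $d=2$ also shows that normality of $C_p(X)$ is not preserved by squaring.

\begin{cor}\label{square}
There is a separable, $\sigma$-compact, one-dimensional space $X$ such that $C_p(X)$ is Lindel\"of and $C_p(X)\times C_p(X)$ is not normal. Moreover, neither $C_p(X\times X)$ nor $C_p(X\times[0,1])$ is Lindel\"of.
\end{cor}
\begin{proof}
Take $d=2$ in Theorem \ref{main}. A theorem of Reznichenko says that if $C_p(Y)$ is normal, then all its closed discrete subsets are countable (see \cite[\S I.5]{ArhBook}). Therefore $C_p(X)^2=C_p(X\times\{0,1\})$ is not normal. The spaces $X\times X$ and $X\times[0,1]$ are $\sigma$-compact, hence normal, and each contains a closed copy of $X\times\{0,1\}$. By Tietze's theorem, restriction maps their function spaces continuously onto $C_p(X)^2$.
\end{proof}

We finish with a version for weak topologies. A Banach space is {\it weakly compactly generated} (WCG) if it is the closed span of a weakly compact set, and the spaces homeomorphic to weakly compact subsets of Banach spaces are the {\it Eberlein compacta}. We need two classical facts, both of which can be found in \cite{Fabian}. The first is that $C(K)$ is WCG for every Eberlein compactum $K$. The second is Grothendieck's theorem: for any compact $K$, the weak and pointwise topologies agree on every bounded pointwise compact subset of $C(K)$.

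\begin{cor}\label{normed}
For every $n\in\N$ there is a linear subspace $N$ of a WCG Banach space such that $N^n$ is weakly Lindel\"of and $N^{n+1}$ is not.
\end{cor}
\begin{proof}
Let $X$ be the space constructed for $d=n+1$. By Lemma \ref{pieces}, $X=\bigcup_{l\in\N}K_l$, where each $K_l$ is a metrizable compactum or the product of one with the one-point compactification of a discrete space. These are Eberlein compacta, so the $c_0$-sum $Y$ of the spaces $C(K_l)$ is WCG. For a bounded function $h\in C(X)$, put $Jh=(2^{-l}h|_{K_l})_{l\in\N}\in Y$, and let $N$ be the range of $J$. We apply $J$ to tuples coordinatewise.

The map $J$ is injective, and $J^{-1}:(N,\text{weak})\to C_p(X)$ is continuous. The maps $z_\alpha$ are bounded, so by Proposition \ref{discrete} the points $Jz_\alpha$ form an uncountable weakly closed discrete subset of $N^{n+1}$.

Now let $\Gamma_1=\{(p,h)\in\Gamma:\sup_{x}\Vert h(x)\Vert\le1\}$. It is a closed subset of the product of the first countable Lindel\"of space $P$ and a compact space. Hence it is a Lindel\"of $k$-space (see \cite[\S3.3]{Engelking}). On each compact subset of $\Gamma_1$, the maps $(p,h)\mapsto h|_{K_l}$ are weakly continuous by Grothendieck's theorem. The same then holds for $(p,h)\mapsto Jh$, since the tails of $Jh$ are uniformly small in norm. As $\Gamma_1$ is a $k$-space, this last map is weakly continuous on all of $\Gamma_1$. Its range $L$ is therefore weakly Lindel\"of, and Lemma \ref{onto} gives $N^n=\bigcup_{k\in\N}kL$.
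\end{proof}

\begin{rem}
The space $N$ is not complete, since all finite powers of a closed subspace of a WCG space are weakly Lindel\"of \cite{Talagrand}. We do not know whether the dimension $d-1$ in Theorem \ref{main} can be lowered when $3\le d<\omega$.
\end{rem}

\end{document}
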